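\documentclass[a4paper,11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb}
\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\D}{\mathbb D}
\newcommand{\PP}{\mathbb P}
\newcommand{\cC}{\mathcal C}
\newcommand{\po}{\pi_1^{\rm orb}}
\newcommand{\dto}{\dashrightarrow}
\DeclareMathOperator{\Supp}{Supp}
\DeclareMathOperator{\Hom}{Hom}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\begin{document}
\title[THE DECOMPOSITION THEOREM IN CLASS $\cC$]{THE DECOMPOSITION THEOREM FOR SINGULAR SPACES OF FUJIKI'S CLASS $\cC$}
\author{Claude}
\date{Autonomous unpublished manuscript}
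\maketitle

\section{\bf INTRODUCTION.}

We extend the singular Beauville--Bogomolov decomposition beyond the K\"ahler category. Let $X$ be a compact complex space with klt singularities and $c_1(X)=0$. Assume only that $X$ is in Fujiki's class $\cC$, that is, bimeromorphic to a compact K\"ahler manifold. We prove (Theorem \ref{main}) that a finite cover of $X$, \'etale in codimension one, is \emph{biholomorphic} to a product
$$T\times\prod Y_i\times\prod Z_j$$
of a torus, of Calabi--Yau spaces and of hyperk\"ahler spaces. The $Y_i$ and $Z_j$ have simply connected smooth loci, and they are unique.

The theorem also covers klt pairs $(X,\Delta)$ of class $\cC$ with $c_1(K_X+\Delta)=0$. There is then one more factor $F$, which is rationally connected and has simply connected smooth locus. If $-(K_X+\Delta)$ is only nef, and more generally for generalized klt Calabi--Yau pairs, the same holds with $T\times F$ replaced by a flat $F$-bundle over $T$. One can neither drop the class $\cC$ hypothesis nor weaken klt to log canonical (see \S7).

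For K\"ahler manifolds the decomposition is due to Bogomolov and Beauville ([Bog74], [Bea83]). Campana [C04, Th\'eor\`eme 6.4] proved it for K\"ahler spaces with quotient singularities. Klt singularities were treated in [Dr18], [GGK19], [HP19] in the projective case, and in [BGL22] in the K\"ahler case. The simple connectedness of the smooth loci was then obtained in [FGSW26]. After [CH19] and [MW21], the structure theorem for K\"ahler generalized pairs was proved in [MWWZ]. Outside the K\"ahler category, the closest work is [BCDG25]. It conjectures the decomposition for \emph{manifolds} of class $\cC$ with $c_1=0$, and proves it for those which are Moishezon or of dimension at most four. See also [LS26] for smooth deformations of K\"ahler manifolds. Our concern is with singular spaces, with boundaries, and with nef anticanonical classes.

As in [BCDG25], we first replace $X$ by a K\"ahler space isomorphic to it in codimension one (\S4), using the minimal model program of [HX26]. We decompose this model, with simply connected factors, in \S5. The main difficulty is to come back to $X$. On a manifold, the splitting of the tangent bundle gives two regular foliations, and so a local product structure. On a projective or K\"ahler space one can decompose a polarization. Here neither tool is available. The main new ingredient is Theorem \ref{split}: \emph{a bimeromorphic contraction of a product is again a product, as soon as its singularities are of klt type}. It holds for compact complex spaces, with no positivity assumption.

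The results we use are stated where they are needed. Several of them, in particular those of [HX26], [MWWZ], [FGSW26] and [Fu26], are quoted from preprints.

\section{\bf R\'ESUM\'E.}

Nous \'etendons la d\'ecomposition de Beauville--Bogomolov aux paires klt de la classe $\cC$ de Fujiki. Les facteurs autres que le tore sont uniques, et leur lieu lisse est simplement connexe. Lorsque la classe anticanonique est seulement nef, le facteur rationnellement connexe forme un fibr\'e plat sur le tore. Le point essentiel est qu'une contraction bim\'eromorphe d'un produit, si elle est de type klt, est encore un produit.

\section{\bf ADMISSIBLE PAIRS.}

A {\bf space} is a normal, compact and connected complex space $X$. Its smooth locus is denoted by $X^*$. An open subset is {\bf big} if its complement is analytic of codimension at least two. A bimeromorphic map $\psi:X\dto X'$ is a {\bf contraction} if $\psi^{-1}$ is an open embedding on a big open subset of $X'$. It is {\bf small} if $\psi$ and $\psi^{-1}$ are both contractions.

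Following [C04], we put $\po(X):=\pi_1(X^*)$. This group is finitely generated. A {\bf finite orbifold cover} of $X$ is a finite surjective map from a space to $X$ which is \'etale over $X^*$. By the Grauert--Remmert theorem, these covers correspond to the subgroups of finite index of $\po(X)$. A small map identifies the groups $\po$, as well as the holomorphic tensors on the smooth loci. It lifts to small maps between corresponding covers. A group is {\bf almost abelian} if it has an abelian subgroup of finite index.

We say that $X$ is {\bf of klt type} if each point has a neighbourhood $U$ with an effective $\R$-divisor $\Theta$ such that $(U,\Theta)$ is klt. The singularities of $X$ are then rational. If a product is of klt type, so is each factor, as one sees by restricting $\Theta$ to a general slice.

We use the language of [KM98], and the negativity lemma: if $p$ is a proper bimeromorphic morphism and $E$ is an $\R$-Cartier divisor such that $-E$ is $p$-nef and $p_*E\geq0$, then $E\geq0$.

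\begin{definition}\label{adm}
Let $\Delta$ be an effective $\R$-divisor on a space $X$. The pair $(X,\Delta)$ is {\bf admissible} if there are a resolution $\pi:M\to X$ with $M$ K\"ahler, and an $\R$-divisor $B$ on $M$ with simple normal crossing (snc) support and coefficients $<1$, such that
$$\pi_*B=\Delta\qquad\hbox{and}\qquad -c_1(K_M+B)\ \hbox{ is nef.}$$
\end{definition}

The divisor $B$ need not be effective. We may replace $M$ by a higher model and $K_M+B$ by its pull-back. So we can assume that $\pi$ is projective, and that its exceptional locus together with $\Supp B$ is an snc divisor. When $X$ is K\"ahler, the admissible pairs are the generalized klt pairs of Calabi--Yau type of [MWWZ], with nef part $-c_1(K_M+B)$.

\begin{example}
Let $(X,\Delta)$ be a klt pair with $X$ in the class $\cC$. Suppose that $-(K_X+\Delta)$ is nef, in the sense that its pull-back to a K\"ahler resolution is nef. Then $(X,\Delta)$ is admissible: take $K_M+B=\pi^*(K_X+\Delta)$. This applies in particular when $c_1(K_X+\Delta)=0$ in $H^2(X,\R)$.

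Such a space need not be K\"ahler. Flop one line on a general quintic threefold. The result has $b_2=1$, and the transform of the hyperplane class is positive on some curves and negative on the flopped one. Products, and their quotients by finite groups acting freely in codimension one, give singular examples.
\end{example}

\begin{lemma}\label{basic}
Let $(X,\Delta)$ be admissible.

{\bf (1)} $X$ is of klt type. If $X$ is projective, it carries a global klt boundary.

{\bf (2)} If $\psi:X\dto X'$ is a contraction, then $(X',\psi_*\Delta)$ is admissible.

{\bf (3)} If $\nu:\bar X\to X$ is a finite orbifold cover, then $(\bar X,\nu^*\Delta)$ is admissible.

{\bf (4)} If $F$ is a general fibre of a fibration $X\to Y$, then $(F,\Delta|_F)$ is admissible.
\end{lemma}

\begin{proof}
(1) This is standard (compare [DHY23, \S2]). Over a small Stein open set $U\subset X$, the $\R$-divisor $N=-(K_M+B)$ is $\pi$-nef, and it is $\pi$-big because $\pi$ is bimeromorphic. Kodaira's lemma and Bertini's theorem give $0\leq\Theta\sim_\R N$ such that $B+\Theta$ is sub-klt. Since $K_M+B+\Theta\sim_\R0$ over $U$, the pair $(U,\Delta+\pi_*\Theta)$ is klt. If $X$ is projective, apply the same argument globally to $N+\pi^*A$, with $A$ ample.

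(2) Choose $M$ dominating $X'$. Every prime divisor of $X'$ is the transform of a divisor of $X$, so the image of $B$ on $X'$ is $\psi_*\Delta$.

(3) Pull $K_M+B$ back to a K\"ahler log resolution of $\bar X$ dominating $M$. The coefficients remain $<1$ by the ramification formula [KM98, 5.20]. The image on $\bar X$ of the new divisor is $\nu^*\Delta$, because $\nu$ is \'etale in codimension one.

(4) Restrict $B$ to a general fibre of $M\to Y$.
\end{proof}

\section{\bf K\"AHLER MODELS.}

We need the following case of the K\"ahler minimal model program. Braces denote cohomology classes.

\begin{theorem}[{[HX26, Theorems 1.1 and 1.5, Corollary 1.8]}]\label{hx}
Let $M$ be a compact K\"ahler manifold, $B'$ an snc $\R$-divisor with coefficients in $[0,1)$, and $\eta$ a K\"ahler class such that $\alpha=c_1(K_M+B')+\eta$ is big. Then there is a contraction $\phi:M\dto X'$ to a K\"ahler space on which every reflexive sheaf of rank one is $\Q$-Cartier, with the following property. On a common resolution $p:W\to M$, $q:W\to X'$, one has
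$$p^*\alpha=q^*\alpha'+\{R\},$$
where $\alpha'$ is nef, $R\geq0$ is $q$-exceptional, and the components of $p_*R$ are exactly the divisors contracted by $\phi$.
\end{theorem}

\begin{proposition}\label{model}
Let $(X,\Delta)$ be admissible. There is a small map $X\dto X'$ with $X'$ K\"ahler. If $\Delta'$ is the transform of $\Delta$, then $(X',\Delta')$ is admissible. If $(X,\Delta)$ is klt with $c_1(K_X+\Delta)=0$, the same holds for $(X',\Delta')$.
\end{proposition}

\begin{proof}
Choose an effective $\R$-divisor $G$ on $M$, whose components are exactly the $\pi$-exceptional divisors, such that $B+G$ has coefficients in $[0,1)$. Fix a K\"ahler class $\omega$. For $\varepsilon>0$, apply Theorem \ref{hx} with
$$B'=B+G,\qquad \eta=-c_1(K_M+B)+\varepsilon\omega,\qquad\alpha=\{G\}+\varepsilon\omega.$$
We show that, for a suitable $\varepsilon$, the map $\phi$ contracts exactly the components of $G$.

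The class $\{R-p^*G\}=\varepsilon p^*\omega-q^*\alpha'$ is $q$-nef, and $q_*(p^*G-R)\geq0$. Hence $R\leq p^*G$ by the negativity lemma. So $\phi$ contracts only components of $G$, and $G_\varepsilon:=G-p_*R$ satisfies $0\leq G_\varepsilon\leq G$. Moreover
$$p^*(\{G_\varepsilon\}+\varepsilon\omega)=q^*\alpha'+\{R-p^*p_*R\}.$$
The divisor $R-p^*p_*R$ is $p$-exceptional and its opposite is $p$-nef, so it is effective. Let $A_\varepsilon\subset M$ be the analytic set, of codimension at least two, over which $p$ is not an isomorphism. We obtain
$$(\{G_\varepsilon\}+\varepsilon\omega)\cdot C\geq0\quad\hbox{for every irreducible curve } C\not\subset A_\varepsilon.$$

Suppose that some component of $G$ is not contracted, for a sequence $\varepsilon_k\to0$. A subsequence of the $G_{\varepsilon_k}$ then converges to an effective $\pi$-exceptional divisor $G_0\neq0$. We have $G_0\cdot C\geq0$ for every irreducible curve $C$ contained in no $A_{\varepsilon_k}$.

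Put $n=\dim X$ and $d=\dim\pi(\Supp G_0)\leq n-2$. Work over a Stein neighbourhood of a general point of a $d$-dimensional component of $\pi(\Supp G_0)$. Cut $M$ by $d$ very general hypersurfaces coming from this neighbourhood, and by $n-2-d$ very general $\pi$-very ample ones. We get a smooth surface $\Sigma$ on which $\pi$ is generically finite. The divisor $G_0|_\Sigma$ is nonzero and effective. Its components are compact curves contracted by $\pi$, and none lies in an $A_{\varepsilon_k}$. Thus $(G_0|_\Sigma)^2\geq0$. This contradicts the negative definiteness of the intersection form on contracted curves.

So for some $\varepsilon$ the maps $\pi$ and $\phi$ contract the same divisors, and $X\dto X'$ is small. The pair $(X',\Delta')$ is admissible by Lemma \ref{basic}.

For the last assertion, write $K_W+B_W=p^*\pi^*(K_X+\Delta)$. The divisor $K_W+B_W-q^*(K_{X'}+\Delta')$ is $q$-exceptional and $q$-numerically trivial, so it is zero. Hence $(X',\Delta')$ is klt and $q^*c_1(K_{X'}+\Delta')=0$. Finally $q^*$ is injective on $H^2(X',\R)$, since $X'$ has rational singularities.
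\end{proof}

\section{\bf UNIFORMISATION OF THE K\"AHLER MODEL.}

A map $(X,\Delta)\to Y$ is a {\bf flat bundle} with fibre $(F,\Delta_F)$ if it is the quotient of $\widetilde Y\times(F,\Delta_F)$ by $\pi_1(Y)$. Here $\widetilde Y$ is the universal cover of $Y$, and $\pi_1(Y)$ acts on the second factor through a representation in ${\rm Aut}(F,\Delta_F)$. Such maps are also called locally constant fibrations.

\begin{theorem}\label{known}
Let $X$ be a K\"ahler space.

{\bf (1)} {\rm [BGL22, Theorem A]} If $X$ is klt with $c_1(X)=0$, it has a finite orbifold cover $T\times S$, where $T$ is a torus and $S=\prod Y_i\times\prod Z_j$. The factors of $S$ have canonical singularities and trivial canonical sheaf. The algebra of holomorphic forms on $Y_i^*$ (resp. $Z_j^*$) is generated by a volume form of degree at least $3$ (resp. by a symplectic form).

{\bf (2)} {\rm [MWWZ, Theorem 1.1]} If $(X,\Delta)$ is admissible, it has a finite orbifold cover which is a flat bundle, with rationally connected fibre, over a K\"ahler klt space with $c_1=0$.

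{\bf (3)} {\rm [MWWZ, Corollary 1.4]} If $(X,\Delta)$ is klt with $c_1(K_X+\Delta)=0$, it has a finite orbifold cover $(F,\Delta_F)\times T\times S$, with $F$ rationally connected and $T,S$ as in (1).

{\bf (4)} {\rm [FGSW26]} If $X$ is klt with $c_1(X)=0$, then $\po(X)$ is almost abelian.
\end{theorem}

In (4) it is enough to quote the projective case. Indeed $X$ has a projective locally trivial deformation [BGL22, Theorem B], and such a deformation does not change the topology of the smooth locus [AV21].

We also need the analogue of (4) for the rationally connected fibre. Let $D=\sum(1-1/m_i)D_i$ be a divisor on $X$, with the $D_i$ prime and the $m_i$ positive integers. We denote by $\pi_1(X,D)$ the quotient of $\pi_1(X^*\setminus\Supp D)$ by the relations $\gamma_i^{m_i}=1$, where $\gamma_i$ is a meridian of $D_i$.

For ordinary projective pairs these groups are studied by Braun and Figueroa [BF26], and induction along Mori fibrations is a known approach to them. We give a proof because we need generalized pairs.

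\begin{proposition}\label{pi}
Let $(X,\Delta)$ be admissible with $X$ projective, and let $D\leq\Delta$ be as above. Then $\pi_1(X,D)$ is almost abelian.
\end{proposition}

The proof uses two further results.

{\bf (a)} If $(\Phi,D)$ is a projective klt pair with $D$ as above and $-(K_\Phi+D)$ ample, then $\pi_1(\Phi,D)$ is finite [Br21, Theorem 2].

{\bf (b)} Let $f:X\to Z$ be a fibration of normal projective varieties, with $(X,\Delta)$ admissible. For a prime divisor $P\subset Z$, let $t_P$ be the largest $t$ such that $(M,B+t(f\pi)^*P)$ is sub-lc over the generic point of $P$. Put $\Delta_Z=\sum(1-t_P)P$. Then $(Z,\Delta_Z)$ is admissible. This is the canonical bundle formula for generalized klt pairs. See [Fi20] for rational coefficients, and [CHLX23], [HaP24] for real ones.

\begin{proof}
We use induction on $\dim X$, the case of a point being trivial.

Let $X\dto X_1$ be a contraction, and $D_1$ the image of $D$. A big open subset of $X_1^*$ embeds in $X^*$ as a Zariski open set. Hence $\pi_1(X,D)$ is a quotient of $\pi_1(X_1,D_1)$. By Lemma \ref{basic}(2), we may therefore replace $X$ by any projective contraction of it.

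By Lemma \ref{basic}(1) and [BCHM10], $X$ has a small $\Q$-factorialization, so we may assume that $X$ is $\Q$-factorial. The negativity lemma gives $\pi^*(K_X+\Delta)\leq K_M+B$. Thus $(X,\Delta)$ and $(X,D)$ are klt. The divisor
$$-(K_X+D)=(\Delta-D)-\pi_*(K_M+B)$$
is pseudoeffective.

Suppose that $K_X+D$ is pseudoeffective too. It is then numerically trivial, and so it is torsion [Am05, Theorem 4.2]. Its index one cover $\widetilde X\to X$ ramifies to order $m_i$ along $D_i$, and along no other divisor. The variety $\widetilde X$ is klt with trivial canonical class, and $\po(\widetilde X)$ maps onto a subgroup of finite index of $\pi_1(X,D)$. We conclude by Theorem \ref{known}(4).

Otherwise, by [BCHM10, Corollary 1.3.3], we may assume that there is a fibration $f:X\to Z$ with $\dim Z<\dim X$ and $-(K_X+D)$ relatively ample, the pair $(X,D)$ still being klt. Let $\Phi$ be a general fibre. Choose a dense Zariski open set $Z^\circ\subset Z^*$ such that
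$$X^\circ:=f^{-1}(Z^\circ)\cap(X^*\setminus\Supp D)\longrightarrow Z^\circ$$
is a topological fibre bundle with fibre $\Phi^\circ=\Phi^*\setminus\Supp D$. The sequence
$$\pi_1(\Phi^\circ)\to\pi_1(X^\circ)\to\pi_1(Z^\circ)\to1$$
is exact, and $\pi_1(X^\circ)$ maps onto $\Gamma:=\pi_1(X,D)$. The image $K$ of $\pi_1(\Phi^\circ)$ in $\Gamma$ is therefore normal, and $\Gamma/K$ is a quotient of $\pi_1(Z^\circ)$. The group $K$ is a quotient of $\pi_1(\Phi,D|_\Phi)$, so it is finite by (a).

For each prime divisor $P\subset Z\setminus Z^\circ$, choose a prime divisor $Q$ of $X$ with $f(Q)=P$. Let $a$ be its multiplicity in $f^*P$, and let $1-1/m$ be its coefficient in $D$ (possibly $m=1$). Put $n_P=am$ and $D_Z=\sum(1-1/n_P)P$. A meridian of $Q$ maps to a conjugate of the $a$-th power of a meridian of $P$. Hence $\Gamma/K$ is a quotient of $\pi_1(Z,D_Z)$.

Since $\Delta\geq D$, we have $(1-1/m)+at_P\leq1$, that is, $t_P\leq1/n_P$. Thus $D_Z\leq\Delta_Z$. By (b) and induction, $\Gamma/K$ is almost abelian. So $\Gamma$ has a finitely generated subgroup of finite index whose commutator subgroup is finite. The centre of such a group has finite index, and $\Gamma$ is almost abelian.
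\end{proof}

\begin{proposition}\label{kahler}
Let $(X,\Delta)$ be admissible with $X$ K\"ahler. It has a finite orbifold cover $(V,\Delta_V)\times S$, where $S$ is as in Theorem \ref{known}(1), where $(V,\Delta_V)$ is a flat bundle over a torus $T$ with projective rationally connected fibre $F$, and where
$$\po(F)=\po(S)=1.$$
If $(X,\Delta)$ is klt with $c_1(K_X+\Delta)=0$, the bundle can be taken trivial. If moreover $\Delta=0$, then $F$ can be taken to be a point.
\end{proposition}

\begin{proof}
Call a finite orbifold cover $X_1$ of $X$ \emph{fibred} if it is a flat bundle, with rationally connected fibre $F$, over a product $T\times S$ as in Theorem \ref{known}(1). Every finite orbifold cover is dominated by a fibred one. To see this, apply Theorem \ref{known}(2) to it, and pull the bundle back to the cover of its base given by (1). In the two special cases of the statement we use (3), respectively (1), instead. The bundle is then trivial, respectively has a point as fibre.

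Let $X_1$ be fibred. The fibre $F$ is K\"ahler and Moishezon, with rational singularities, so it is projective [Na02]. By Lemma \ref{basic}(4) and Proposition \ref{pi}, the group $\po(F)$ is almost abelian. So is $\po(S)$, by Theorem \ref{known}(4). Let $K$ be the kernel of $\po(X_1)\to\pi_1(T)$. Since $X_1^*\to T\times S^*$ is a bundle with fibre $F^*$, there is an exact sequence
\begin{equation}\label{seq}
\po(F)\to K\to\po(S)\to1.
\end{equation}
In particular $\po(X_1)$, and hence $\po(X)$, is virtually polycyclic.

Next, $\Hom(K,\Z)=0$. Indeed, let $N$ be $F$ or $S$, and let $\widehat N$ be a K\"ahler resolution which is an isomorphism over $N^*$. The classes of the exceptional divisors are linearly independent, by the negativity lemma. The Gysin sequence then gives $b_1(N^*)=b_1(\widehat N)=2h^{1,0}(\widehat N)=0$. The claim follows from \eqref{seq}.

A virtually polycyclic group has a subgroup of finite index which is poly-$\Z$, that is, an iterated extension of infinite cyclic groups. Every subgroup of a poly-$\Z$ group is poly-$\Z$, and so maps onto $\Z$ unless it is trivial. We can therefore choose the fibred cover $X_1$ with $\po(X_1)$ poly-$\Z$, and then $K=1$.

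By \eqref{seq} we get $\po(S)=1$, and so $\pi_1(S)=1$. The monodromy thus factors through $\pi_1(T)$, which means that $X_1=V\times S$ with $V$ a flat bundle over $T$. Since $\pi_2(T)=0$, the group $\po(F)$ injects into $K$. It is therefore trivial.
\end{proof}

\section{\bf THE SPLITTING THEOREM.}

It remains to carry the product structure from the K\"ahler model back to $X$. For projective or K\"ahler spaces, statements of this kind are in [KL09], [Dr18, \S4] and [BGL22, Lemma 7.5]. Our argument uses only the following two local properties of the singularities.

\begin{theorem}\label{local}
Let $X$ be of klt type, and let $r:\widehat X\to X$ be a projective resolution.

{\bf (1)} {\rm [KS21]} For every open set $U\subset X$, each holomorphic form on $U\cap X^*$ extends to a holomorphic form on $r^{-1}(U)$.

{\bf (2)} {\rm [Fu26]} The fibres of $r$ are rationally chain connected.
\end{theorem}

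In the algebraic case, (2) is a theorem of Hacon and McKernan.

\begin{theorem}\label{split}
Let $M_1$, $M_2$ and $X$ be spaces, with $X$ of klt type, and let $\psi:M_1\times M_2\dto X$ be a contraction. Then there are bimeromorphic maps $\psi_i:M_i\dto X_i$ and an isomorphism $X\cong X_1\times X_2$ under which $\psi=\psi_1\times\psi_2$. If $\psi$ is small, so are $\psi_1$ and $\psi_2$.
\end{theorem}

The last assertion follows from the first: if $\psi_i^{\pm1}$ contracts a divisor, then $\psi^{\pm1}$ contracts its product with the other factor. For the first assertion we may replace the $M_i$ by modifications, and so we assume them smooth.

The map $\psi$ identifies a Zariski open set $\Omega\subset M_1\times M_2$ with a big open set $X^\circ\subset X^*$. On $X^\circ$ we thus have $d=d_1+d_2$, where $d_i$ is the differential along $M_i$. Let $\D$ be the unit disc.

\begin{lemma}\label{discs}
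Let $\gamma_i:\D\to M_i$ be holomorphic maps such that $\gamma_1(\D)\times\gamma_2(\D)$ meets $\Omega$. Then the meromorphic map
$$g:\D^2\dto X,\qquad g(x,y)=\psi(\gamma_1(x),\gamma_2(y)),$$
is holomorphic.
\end{lemma}

\begin{proof}
Suppose that $(x_0,y_0)$ is a point of indeterminacy. Let $\Sigma$ be a resolution of the graph of $g$, and $\tilde g:\Sigma\to X$ the induced holomorphic map. There is an irreducible curve $C\subset\Sigma$ over $(x_0,y_0)$ on which $\tilde g$ is not constant. Let $c$ be a general point of $C$. Choose a holomorphic function $f$ on a neighbourhood $U$ of $\tilde g(c)$ such that $f\circ\tilde g$ is not constant on $C$ near $c$.

The forms $d_1f$ and $d_2f$ are holomorphic on $U\cap X^\circ$. They extend to $U\cap X^*$ by Hartogs' theorem, and then to $r^{-1}(U)$ by Theorem \ref{local}(1). The map $\tilde g$ lifts to $\widehat X$ outside a discrete subset of $\Sigma$. By Hartogs' theorem again, the forms $\alpha_i=\tilde g^*(d_if)$ are holomorphic near $c$. The identities
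$$d(f\circ\tilde g)=\alpha_1+\alpha_2,\qquad\alpha_1\wedge dx=0,\qquad\alpha_2\wedge dy=0$$
hold on a dense open set, and so everywhere near $c$.

The function $x-x_0$ vanishes along $C$. As $c$ is general, we can write $x-x_0=u^k$ near $c$, where $k\geq1$ and $u$ is a local coordinate with $C=\{u=0\}$. Then $\alpha_1\wedge du=0$, so $\alpha_1$ is a holomorphic multiple of $du$. Its pull-back to $C$ is therefore zero. The same argument with $y-y_0$ applies to $\alpha_2$. Hence $f\circ\tilde g$ is constant on $C$ near $c$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{split}]
Let $\Gamma\subset M_1\times M_2\times X$ be the graph of $\psi$, and $I\subset M_1\times M_2$ its locus of indeterminacy.

\smallskip
\emph{Step 1. We may assume that $I$ contains no slice $\{a\}\times M_2$ or $M_1\times\{b\}$.}

By the flattening theorem [Hi75], after a modification of $M_1$ all fibres of $\Gamma\to M_1$ have dimension $\dim M_2$. For every $a\in M_1$, the fibre of $\Gamma\to M_1\times M_2$ over $(a,b)$ is then finite for general $b$. By Zariski's main theorem, such a point $(a,b)$ is not in $I$. Now modify $M_2$ in the same way. This does not change a dense open subset of $M_2$, so the first property is preserved. We choose $\Omega$ for these new smooth models.

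\smallskip
\emph{Step 2. The map $\psi$ is then holomorphic.}

Let $(a,b,z)$ and $(a,b,z')$ be points of $\Gamma$. It suffices to show that $z=z'$. By Step 1,
$$I_1=\{a':(a',b)\in I\}\quad\hbox{and}\quad I_2=\{b':(a,b')\in I\}$$
are proper analytic subsets of $M_1$ and $M_2$. Since $\Gamma$ is irreducible, each of its points is the centre of a holomorphic disc which is not contained in a given proper analytic subset.

Choose a disc $(\gamma_1,\gamma_2,\zeta)$ in $\Gamma$, centred at $(a,b,z)$, such that $\gamma_2(\D)\not\subset I_2$ and $(\gamma_1(t_0),\gamma_2(t_0))\in\Omega$ for some $t_0$. The set
$$A=\{a'\in M_1:(a',\gamma_2(t_0))\notin\Omega\}$$
is a proper analytic subset of $M_1$. Choose next a disc $(\gamma_1',\gamma_2',\zeta')$ in $\Gamma$, centred at $(a,b,z')$, such that $(\gamma_1',\gamma_2')(\D)$ meets $\Omega$ and $\gamma_1'(\D)\not\subset I_1\cup A$.

Lemma \ref{discs} applies to the three pairs $(\gamma_1,\gamma_2)$, $(\gamma_1',\gamma_2')$ and $(\gamma_1',\gamma_2)$. Call the resulting holomorphic maps $g$, $g'$ and $g''$. We have $g(t,t)=\zeta(t)$ and $g'(t,t)=\zeta'(t)$, so $g(0,0)=z$ and $g'(0,0)=z'$. For $x$ and $y$ outside discrete subsets of $\D$,
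$$g(0,y)=\psi(a,\gamma_2(y))=g''(0,y),\qquad g''(x,0)=\psi(\gamma_1'(x),b)=g'(x,0).$$
Letting $x$ and $y$ tend to $0$, we get $z=g''(0,0)=z'$.

\smallskip
\emph{Step 3. Construction of the factors.}

Let $E\subset M_1$ be a connected compact analytic set. The set of $b\in M_2$ for which $\psi(E\times\{b\})$ is a point is closed. It is also open, because for $b'$ near such a $b$ the set $E\times\{b'\}$ is mapped into a Stein open set. So it is empty or equal to $M_2$.

It follows that the Stein factorization $\psi_1:M_1\to X_1$ of $\psi(\cdot,b)$ does not depend on $b$. Define $\psi_2:M_2\to X_2$ in the same way. The map $\psi$ is constant on the fibres of $\psi_1\times\psi_2$. Since $X_1\times X_2$ is normal, we obtain
$$\psi=h\circ(\psi_1\times\psi_2)$$
with $h:X_1\times X_2\to X$ holomorphic. By construction, $h$ is finite on every slice $X_1\times\{x_2\}$ and $\{x_1\}\times X_2$. As $\psi$ is bimeromorphic, so are $\psi_1$, $\psi_2$ and $h$.

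\smallskip
\emph{Step 4. The map $h$ is an isomorphism.}

Since $X$ is normal, it suffices to show that $h$ is injective. Suppose that a fibre $h^{-1}(z)$ has more than one point. Choose a projective resolution of $X$ which factors through $h$. By Theorem \ref{local}(2), there is a nonconstant holomorphic map $(u_1,u_2):\PP^1\to h^{-1}(z)$. Consider
$$v:\PP^1\times\PP^1\to X,\qquad v(s,t)=h(u_1(s),u_2(t)).$$
It contracts the diagonal to $z$. The graph of an automorphism of $\PP^1$ close to the identity is mapped into a Stein neighbourhood of $z$, and it meets the diagonal. So it is also contracted to $z$. These graphs cover a nonempty open set, hence $v$ is constant. Since $h$ is finite on slices, $u_1$ and $u_2$ are constant. This is a contradiction.
\end{proof}

We can now state the decomposition theorem.

\begin{theorem}\label{main}
Let $(X,\Delta)$ be an admissible pair, for instance a klt pair of class $\cC$ with $-(K_X+\Delta)$ nef. There is a finite orbifold cover $\nu:\bar X\to X$ with
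$$(\bar X,\nu^*\Delta)\cong(V,\Delta_V)\times\prod_iY_i\times\prod_jZ_j.$$
Here the $Y_i$ are {\bf Calabi--Yau}, the $Z_j$ are {\bf hyperk\"ahler}, and $(V,\Delta_V)$ is a flat bundle over a complex torus $T$. Its fibre $(F,\Delta_F)$ is Moishezon and rationally connected, with $\po(F)=1$. Moreover:

{\bf (1)} If $(X,\Delta)$ is klt with $c_1(K_X+\Delta)=0$, one can take $(V,\Delta_V)=T\times(F,\Delta_F)$. If in addition $\Delta=0$, then $V=T$.

{\bf (2)} The pair $(F,\Delta_F)$ and the factors $Y_i$, $Z_j$ are unique up to isomorphism and order. The torus $T$ is unique up to isogeny.

{\bf (3)} Each of $V$, $Y_i$, $Z_j$ admits a small map to a K\"ahler space of the same kind.
\end{theorem}

The two terms in bold have the following meaning.

\begin{definition}
Let $N$ be a space of class $\cC$ with canonical singularities, trivial canonical sheaf and $\po(N)=1$. It is {\bf Calabi--Yau} if $\dim N\geq3$ and the algebra of holomorphic forms on $N^*$ is generated by a volume form. It is {\bf hyperk\"ahler} if this algebra is generated by a symplectic $2$-form.
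\end{definition}

\begin{proof}[Proof of Theorem \ref{main}]
\emph{Existence.} Let $X'$ be the K\"ahler model of Proposition \ref{model}, and let $V'\times\prod Y_i'\times\prod Z_j'$ be its cover given by Proposition \ref{kahler}. Write $V'=(\C^q\times F')/\Lambda$ and $T=\C^q/\Lambda$. Let $\bar X$ be the corresponding cover of $X$. It is of klt type by Lemma \ref{basic}, and there is a small map
$$V'\times\prod Y_i'\times\prod Z_j'\dto\bar X.$$
Applying Theorem \ref{split} repeatedly, we get $\bar X\cong V\times\prod Y_i\times\prod Z_j$, and the above map is a product of small maps between the factors. In particular $\nu^*\Delta$ is the pull-back of a divisor $\Delta_V$ on $V$.

The spaces $Y_i$ and $Z_j$ have the same groups $\po$ and the same algebras of forms as $Y_i'$ and $Z_j'$. Their canonical sheaves are trivial and their singularities are rational, hence canonical. So they are Calabi--Yau and hyperk\"ahler respectively.

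In the situation of (1) we have $V'=T\times F'$. In general, we argue as follows. The meromorphic map $a:V\dto T$ is holomorphic on a resolution of $V$, because $T$ is a torus. It is constant on the fibres of this resolution by Theorem \ref{local}(2). So it is holomorphic on $V$.

The translations of $\C^q$ define $q$ commuting vector fields on $V'$, tangent to the boundary. They give vector fields on a big open subset of $V$, which extend to $V$ by normality. Since $V$ is compact, they integrate to an action of $\C^q$ on $(V,\Delta_V)$, lifting the translations of $T$. Put $F=a^{-1}(0)$. Then
$$\C^q\times F\longrightarrow\C^q\times_TV,\qquad(w,x)\longmapsto(w,w\cdot x),$$
is an isomorphism. It exhibits $(V,\Delta_V)$ as a flat bundle, whose monodromy is given by the action of $\Lambda$ on $F$. In particular $F$ is normal.

The small map $V'\dto V$ is $\C^q$-equivariant. The largest open sets which it identifies are therefore invariant, and they meet the fibres in big open sets. We obtain a $\Lambda$-equivariant small map $F'\dto F$. Thus $F$ is connected, Moishezon and rationally connected, with $\po(F)=1$. If $\Lambda$ acts trivially on $F'$, it acts trivially on $F$. If $F'$ is a point, so is $F$. This proves existence, together with (1) and (3).

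\smallskip
\emph{Uniqueness.} Write $N_1,\dots,N_s$ for the factors $Y_i$ and $Z_j$, and put $R=F\times\prod N_k$. We have $\po(\bar X)=\Lambda$. So every finite orbifold cover of $\bar X$ is a bundle with fibre $R$ over a torus isogenous to $T$.

Given two decompositions, pass to a common cover. It carries two such bundle structures. A holomorphic map from the compact simply connected space $R$ to a torus is constant, so the two bundles have the same fibres. This determines $T$ up to isogeny, and $R$ together with its boundary.

It remains to recover the factors from $R$. By Theorem \ref{local}(1) and rational connectedness, $F^*$ carries no nonzero holomorphic form of positive degree. By the K\"unneth formula, the algebra of forms on $R^*$ is therefore generated by the volume forms of the $Y_i$ and the symplectic forms of the $Z_j$.

Fix $x\in R^*$, and let $E_k\subset T_x^*R$ be the cotangent space of $N_k$. The value at $x$ of a global form lies in $\bigwedge(\bigoplus E_k)$. It is invariant under $\prod G_k$, where $G_k$ is $SL(E_k)$ or $Sp(E_k)$ according to the type of $N_k$. If this value is a nonzero product $\theta_1\wedge\dots\wedge\theta_p$ of covectors, with $p\geq1$, then the span of the $\theta_l$ is invariant. The $E_k$ are irreducible and pairwise nonisomorphic representations of $\prod G_k$, so this span is a sum of some of them. Conversely, each $E_k$ is the span given by the volume form of $N_k$.

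The $E_k$ are thus the minimal subspaces which arise in this way, a description which depends only on $R$. They determine the fibres of the projections $R\to N_k$, and hence these projections, up to isomorphism and order. Finally $(F,\Delta_F)$ is a fibre of $R\to\prod N_k$.
\end{proof}

\begin{remark}
By the Bochner principle and the holonomy decomposition of [CGGN22], the singular Ricci-flat metrics on the K\"ahler models $Y_i'$ and $Z_j'$ have holonomy $SU(m)$ and $Sp(m/2)$ respectively, where $m$ is the dimension. So $Y_i$ and $Z_j$ carry Ricci-flat K\"ahler metrics with these holonomy groups on big open subsets. For K\"ahler orbifolds, our factors are therefore those of [C04].
\end{remark}

\begin{remark}
Theorem \ref{split} needs a hypothesis on the singularities. If $C$ is a curve of genus at least two, the diagonal of $C\times C$ can be contracted. The resulting normal surface is singular, and so it is not a product of curves.
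\end{remark}

\section{\bf FUNDAMENTAL GROUPS AND NEF ANTICANONICAL BUNDLES.}

\begin{corollary}\label{group}
Let $(X,\Delta)$ be admissible. Then $\po(X)$ contains $\Z^{2q}$ with finite index, where $q=\dim T\leq\dim X$. In particular $\pi_1(X)$ is almost abelian. If $q=\dim X$, then $\Delta=0$ and $X$ has a torus as a finite orbifold cover.
\end{corollary}

\begin{proof}
We have $\po(\bar X)=\pi_1(T)$, and $\pi_1(X)$ is a quotient of $\po(X)$. If $q=\dim X$, then $\bar X=T$.
\end{proof}

The next statement extends the decomposition of [CH19] and [MWWZ] to the class $\cC$, and in particular to Moishezon manifolds.

\begin{corollary}
Let $X$ be a compact complex manifold of class $\cC$ with $-K_X$ nef. Its universal cover is
$$\C^q\times F\times\prod Y_i\times\prod Z_j,$$
where $F$, $Y_i$, $Z_j$ are compact simply connected manifolds of class $\cC$, which are respectively rationally connected, Calabi--Yau and hyperk\"ahler. If $c_1(X)=0$, then $F$ is a point.
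\end{corollary}

\begin{proof}
The cover $\bar X\to X$ of Theorem \ref{main} is \'etale, so all the factors are smooth. The universal cover of $V$ is $\C^q\times F$.
\end{proof}

\begin{remark}
The following examples show the limits of Theorem \ref{main}.

{\bf (1)} A primary Kodaira surface has trivial canonical bundle, and its fundamental group is not almost abelian. So the theorem fails outside the class $\cC$.

{\bf (2)} The decomposition fails for log canonical singularities, even for projective varieties [BFPT24].

{\bf (3)} Let $L$ be a line bundle of degree zero and infinite order on an elliptic curve. The surface $\PP(\mathcal O\oplus L)$ has nef anticanonical bundle, and none of its finite \'etale covers is a product. So in the nef case the bundle $V\to T$ cannot always be made trivial.
\end{remark}

\section{\bf BIBLIOGRAPHY}

\begingroup
\small\setlength{\parindent}{0pt}\setlength{\parskip}{3pt}

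[Am05] F. Ambro. The moduli b-divisor of an lc-trivial fibration. Compos. Math. 141 (2005), 385--403.

[AV21] E. Amerik, M. Verbitsky. Contraction centers in families of hyperk\"ahler manifolds. Selecta Math. 27 (2021).

[BGL22] B. Bakker, H. Guenancia, C. Lehn. Algebraic approximation and the decomposition theorem for K\"ahler Calabi--Yau varieties. Invent. Math. 228 (2022), 1255--1308.

[Bea83] A. Beauville. Vari\'et\'es k\"ahl\'eriennes dont la premi\`ere classe de Chern est nulle. J. Diff. Geom. 18 (1983), 755--782.

[BFPT24] F. Bernasconi, S. Filipazzi, Zs. Patakfalvi, N. Tsakanikas. A counterexample to the log canonical Beauville--Bogomolov decomposition. arXiv:2407.17260.

[BCHM10] C. Birkar, P. Cascini, C. Hacon, J. McKernan. Existence of minimal models for varieties of log general type. J. Amer. Math. Soc. 23 (2010), 405--468.

[BCDG25] I. Biswas, J. Cao, S. Dumitrescu, H. Guenancia. Geometry of $K$-trivial Moishezon manifolds: decomposition theorem and holomorphic geometric structures. Math. Ann. (2025). arXiv:2306.16729.

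[Bog74] F. Bogomolov. On the decomposition of K\"ahler manifolds with trivial canonical class. Math. USSR Sb. 22 (1974), 580--583.

[Br21] L. Braun. The local fundamental group of a Kawamata log terminal singularity is finite. Invent. Math. 226 (2021), 845--896.

[BF26] L. Braun, F. Figueroa. Fundamental groups and coregularity: klt pairs with trivial and nef log-anticanonical class. arXiv:2610.21358.

[C04] F. Campana. Orbifoldes \`a premi\`ere classe de Chern nulle. The Fano Conference, Univ. Torino (2004), 339--351.

[CH19] J. Cao, A. H\"oring. A decomposition theorem for projective manifolds with nef anticanonical bundle. J. Algebraic Geom. 28 (2019), 567--597.

[CHLX23] G. Chen, J. Han, J. Liu, L. Xie. Minimal model program for algebraically integrable foliations and generalized pairs. arXiv:2309.15823.

[CGGN22] B. Claudon, P. Graf, H. Guenancia, P. Naumann. K\"ahler spaces with zero first Chern class: Bochner principle, Albanese map and fundamental groups. J. reine angew. Math. 786 (2022), 245--275.

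[DHY23] O. Das, C. Hacon, J. I. Y\'a\~nez. MMP for generalized pairs on K\"ahler 3-folds. arXiv:2305.00524.

[Dr18] S. Druel. A decomposition theorem for singular spaces with trivial canonical class of dimension at most five. Invent. Math. 211 (2018), 245--296.

[Fi20] S. Filipazzi. On a generalized canonical bundle formula and generalized adjunction. Ann. Sc. Norm. Super. Pisa 21 (2020), 1187--1221.

[FGSW26] X. Fu, B. Guo, J. Song, J. Wang. Fundamental groups of Calabi--Yau spaces. arXiv:2610.09269.

[Fu26] O. Fujino. Rational chain connectedness in the complex analytic setting. arXiv:2602.19415.

[GGK19] D. Greb, H. Guenancia, S. Kebekus. Klt varieties with trivial canonical class: holonomy, differential forms, and fundamental groups. Geom. Topol. 23 (2019), 2051--2124.

[HaP24] C. Hacon, M. P\u aun. On the canonical bundle formula and adjunction for generalized Kaehler pairs. arXiv:2404.12007.

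[HX26] C. Hacon, L. Xie. On the K\"ahler MMP and the transcendental base-point-free theorem. arXiv:2607.24986.

[Hi75] H. Hironaka. Flattening theorem in complex-analytic geometry. Amer. J. Math. 97 (1975), 503--547.

[HP19] A. H\"oring, T. Peternell. Algebraic integrability of foliations with numerically trivial canonical bundle. Invent. Math. 216 (2019), 395--419.

[KS21] S. Kebekus, C. Schnell. Extending holomorphic forms from the regular locus of a complex space to a resolution of singularities. J. Amer. Math. Soc. 34 (2021), 315--368.

[KL09] J. Koll\'ar, M. Larsen. Quotients of Calabi--Yau varieties. Progr. Math. 270 (2009), 179--211.

[KM98] J. Koll\'ar, S. Mori. Birational geometry of algebraic varieties. Cambridge Univ. Press (1998).

[LS26] K. Liu, Y. Shen. Families of compact complex manifolds with a K\"ahler fibre. arXiv:2612.03350.

[MW21] S. Matsumura, J. Wang. Structure theorem for projective klt pairs with nef anti-canonical divisor. arXiv:2105.14308.

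[MWWZ] S. Matsumura, J. Wang, X. Wu, Q. Zhang. Beauville--Bogomolov--Yau decomposition for K\"ahler generalized pairs. arXiv:2506.23218 (2026 version).

[Na02] Y. Namikawa. Projectivity criterion of Moishezon spaces and density of projective symplectic varieties. Internat. J. Math. 13 (2002), 125--135.

\endgroup
\end{document}
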